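\documentclass[12pt]{amsart}
\usepackage{fullpage,amsfonts,amsmath,amssymb}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}

\newcommand{\h}{\mathfrak h}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fj}{\mathfrak j}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\ini}{in}

\title{On the size of the diagonal coinvariant ring in type $B$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For the Weyl group of type $B_n$ we show that the diagonal coinvariant ring has dimension less than $1.0017\,(2n+1)^n$, so that Gordon's quotient accounts for more than $99.8\%$ of it in every rank. The excess is bounded by means of a cohomology group on $T^*\PP^1$, and this bound is attained for all $n\le 5$.
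\end{abstract}
\maketitle

\section{Introduction}
\subsection{}
Let $W$ be an irreducible Weyl group of rank $n$, with reflection representation $\h$ and Coxeter number $h$. Its diagonal coinvariant ring is
$$D_W=\frac{\C[\h\oplus\h^*]}{\langle \C[\h\oplus\h^*]^W_+\rangle}.$$
In type $A$ this ring has dimension $(h+1)^n$, by a theorem of Haiman, \cite{haiman2}. For general $W$, Gordon proved Haiman's conjecture that $D_W$ has a $W$--stable quotient ring $R_W$ of dimension $(h+1)^n$, \cite{gordon}. He obtained $R_W$ by degenerating a module for a rational Cherednik algebra. Such an argument bounds $\dim D_W$ from below, and leaves open how much of $D_W$ is lost in passing to $R_W$.

\subsection{}
Something is lost already in type $B_n$, where $h=2n$. Haiman's computations give $\dim D_W=9^4+1$ for $B_4$ and $11^5+33$ for $B_5$, \cite[Section 7]{haiman}. Ajila and Griffeth showed that the excess over $(2n+1)^n$ grows at least quadratically in $n$, \cite{AG}. Gordon's lower bound has been extended to complex reflection groups, \cite{griffeth}, and to many quaternionic ones by Cartaya and Griffeth, \cite{CG}, who remark that its closeness to the truth in computed examples is unexplained. Recent work on the sign component in type $B$ can be found in \cite{oblomkov}.

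An upper bound follows from type $A$. Applying Haiman's theorem to the squares of the coordinates gives $\dim D_W\le 4^n(n+1)^{n-1}$, which exceeds Gordon's bound by a factor of order $2^n/n$.

\subsection{}\label{main}
We reduce this factor to a constant very close to $1$. Let $X=T^*\PP^1$ be the minimal resolution of $\C^2/\{\pm1\}$. The bundle $\cO\oplus\cO(1)$ on $X$ has global sections $\C[x,y]$, and we let $\cN$ be the kernel of the evaluation map $\C[x,y]\otimes\cO\to\cO\oplus\cO(1)$. Then
$$C_n=H^1(X,\cO(2)\otimes\cN^{\otimes n})$$
is a module over $\C[x,y]^{\otimes n}=\C[\h\oplus\h^*]$. Put $\overline C_n=C_n\otimes_{\C[\h\oplus\h^*]}D_W$.

\begin{thm}
Let $W$ be the Weyl group of type $B_n$.
\begin{enumerate}
\item $(2n+1)^n\le \dim D_W\le (2n+1)^n+\dim\overline C_n$.
\item For $n=1,\dots,5$ the dimension of $\overline C_n$ is $0,0,0,1,33$, and the upper bound in (1) is attained.
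\item For all $n$ we have $\dim \overline C_n<0.0017\,(2n+1)^n$. Consequently
$$1\le \frac{\dim D_W}{\dim R_W}<1.0017.$$
\end{enumerate}
\end{thm}
The lower bound in (1) is Gordon's. The case $n=5$ shows that $1.0017$ cannot be replaced by $1.0002$, so the uniform bound on the relative excess is optimal to within a factor of nine.

\subsection{}
The proof of the upper bound is commutative. We regard $\C[x,y]$ as a free module over $\C[xy]$ and compute leading coefficients of elements of the ideal generated by the invariants. After adjoining some explicit polynomials $\xi$ to this ideal, the leading coefficients contain complete intersections whose lengths add up to $(2n+1)^n$. The polynomials $\xi$ come from \v Cech cocycles on $X$, and this proves (1).

The module $C_n$ has a filtration whose factors are indexed by sets of at least four points placed at the origin of $\C^2$. The number four is the least $k$ with $H^1(\PP^1,\cO(2-k))\ne0$. It explains why the first discrepancy occurs for $B_4$, and why the discrepancy is so small. The remaining points contribute a tensor power of the ideal $(x,y)^2$, and a second use of leading coefficients bounds its coinvariants in terms of a Bessel function.

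\subsection{}
The theorem falls short of a formula for $\dim D_W$. We do not decide whether $\dim D_W/(2n+1)^n$ converges, and we prove no comparable estimate in type $D$ or in the exceptional types.

\subsection{}
Section 2 produces the leading coefficients, and Section 3 turns them into dimension estimates. Section 4 deals with the module $C_n$. The theorem is proved in Section 5.

\subsection{}
Several ingredients have precedents. The products in Lemma \ref{ci} are analogues of those in the formula of Haglund and Loehr for type $A$, \cite{HL}. Carlsson and Oblomkov explained that formula by a filtration of the coinvariant ring related to Hessenberg varieties, \cite{CO}. The polynomials $F^\pm$ below are modelled on the relations for the cohomology of those varieties found in \cite{AHHM}. Working over $\C[xy]$ is suggested by the description of $(\h\oplus\h^*)/W$ as a Coulomb branch, \cite{KN}. The use of kernel bundles such as $\cN$ is standard in the study of syzygies, \cite{laz}.

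\section{Leading coefficients}
\subsection{}
Let $P=\C[x,y]$, $\m=(x,y)$ and $w=xy$. Let $\fa\subset P$ be the span of the monomials of positive even degree. For $m\ge0$ we write
$$P_m=P^{\otimes m}=\C[x_1,y_1,\dots,x_m,y_m],\qquad v_i=(x_i,y_i),\qquad S=\C[w_1,\dots,w_m].$$
For a set of indices $T$ we put $x^T=\prod_{i\in T}x_i$, and similarly for $y$ and $w$. Let $\cI_m\subset P_m$ be the ideal generated by the power sums $\sum_i a(v_i)$ with $a\in\fa$. These power sums generate the diagonal invariants in type $B$, so $D_W=P_n/\cI_n$. We shall also need
$$E_m=(\m^2)^{\otimes m}/\cI_m(\m^2)^{\otimes m}.$$
Thus $E_0=\C$, and $E_1=\m^2/\m^4$ has dimension $7$.

\subsection{A basis}
Let $M=\m^d$, where $d$ is $0$ or $2$, and set
$$\alpha=-d/2,\qquad \beta=(d+1)/2.$$
For $u\in\R\setminus\frac12\mathbb Z$ let $r(u)$ be the monomial $x^ay^b\in M$ of least degree with $a-b=\lceil 2u\rceil$. These monomials form a $\C[w]$--basis of $M$. For $d=0$ they are $\dots,y^2,y,1,x,x^2,\dots$, and for $d=2$ the three middle ones are multiplied by $w$. By inspection,
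\begin{equation}\label{shift}
x^2r(u-1)=w^{\ep(u)}r(u),\qquad y^2r(u)=w^{2-\ep(u)}r(u-1),
\end{equation}
where $\ep(u)$ is $2$, $1$ or $0$ according as $u<\alpha$, $\alpha<u<\beta$ or $u>\beta$.

\subsection{A filtration}\label{filt}
Call $u\in\R^m$ \emph{generic} if $1,u_1,\dots,u_m$ are linearly independent over $\mathbb Q$, and put $r(u)=r(u_1)\otimes\dots\otimes r(u_m)$. For generic $u$ the elements $r(u')$ with $u'\in u+\frac12\mathbb Z^m$ form an $S$--basis of $M^{\otimes m}$, and the Euclidean norms $\|u'\|$ are distinct.

Let $Q\subset M^{\otimes m}$ be a graded $S$--submodule. Consider the elements of $Q$ which involve only those $r(u')$ with $\|u'\|\le\|u\|$. Their coefficients of $r(u)$ form a homogeneous ideal $\ini_u Q$ of $S$. Filtering by the norm gives
$$\dim M^{\otimes m}/Q=\sum_{u'\in u+\frac12\mathbb Z^m}\dim S/\ini_{u'}Q.$$
We average this over $u\in(0,\frac12)^m$. If $f$ is a measurable function with $\dim S/\ini_uQ\le f(u)$ for all generic $u$, we obtain
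\begin{equation}\label{average}
\dim M^{\otimes m}/Q\le 2^m\int_{\R^m}f(u)\,du .
\end{equation}

Write $\mathbf 1_T\in\R^m$ for the indicator vector of $T$. The following remark identifies leading terms. Suppose that $U\subset A$, and that $u_i-1>u_j$ for all $i\in U$ and $j\in A\setminus U$. Then
\begin{equation}\label{lead}
\|u-\mathbf 1_U+\mathbf 1_T\|<\|u\|\qquad\text{whenever } T\subset A,\ |T|=|U|,\ T\ne U.
\end{equation}
Indeed, the norm is largest when $T$ indexes the $|U|$ largest coordinates of $u-\mathbf 1_U$ within $A$.

\subsection{}\label{relations}
Fix a generic $u$ and let $S_u=S/\ini_u(\cI_mM^{\otimes m})$. A \emph{cut} is a real number $\theta$ different from all $u_i$ and $u_i+1$. For a cut $\theta$ and an integer $a\ge0$ set
$$G_\theta(t)=\prod_{\theta-1<u_k<\theta}(t-w_k),\qquad
F^+_{\theta,a}=\sum_{u_j>\theta}w_j^aG_\theta(w_j),\qquad
F^-_{\theta,a}=\sum_{u_j<\theta-1}w_j^aG_\theta(w_j),$$
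$$\Sigma^+_\theta=\{j:\theta<u_j<\beta\},\qquad \Sigma^-_\theta=\{j:\alpha<u_j+1<\theta\}.$$

\begin{lem}
The following hold in $S_u$.
\begin{enumerate}
\item If $a\ge1$, then $\sum_j w_j^a=0$ and $F^+_{\theta,a}=-F^-_{\theta,a}$.
\item If $\theta>\alpha$, $Z\subset\Sigma^+_\theta$ and $a\ge|Z|$, then $w^{\Sigma^+_\theta\setminus Z}F^+_{\theta,a}=0$.
\item If $\theta<\beta$, $Z\subset\Sigma^-_\theta$ and $a\ge|Z|$, then $w^{\Sigma^-_\theta\setminus Z}F^-_{\theta,a}=0$.
\end{enumerate}
\end{lem}
\begin{proof}
The power sums of the $w_j$ lie in $\cI_m$, and $F^+_{\theta,a}+F^-_{\theta,a}=\sum_{j=1}^m w_j^aG_\theta(w_j)$ is an $S$--linear combination of them. This is (1).

Let $A$ be a set of indices, and let $g\in S[t]$ satisfy $g(w_k)=0$ for all $k\notin A$. Write $e_i$ for the elementary symmetric polynomials in the $x_j^2$ with $j\in A$. Then
\begin{equation}\label{subsum}
\sum_{T\subset A,\,|T|=p}(x^T)^2\sum_{j\in T}g(w_j)
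=\sum_{i=0}^{p-1}(-1)^ie_{p-1-i}\sum_{j=1}^m g(w_j)x_j^{2i+2}\ \in\ \cI_m .
\end{equation}
To prove (2), take $U=\{j:u_j>\theta\}\setminus Z$, $A=U\cup\{j:u_j<\theta-1\}$, $p=|U|$ and
$$g(t)=t^{a-|Z|}G_\theta(t)\prod_{k\in Z}(t-w_k).$$
Multiply \eqref{subsum} by $r(u-\mathbf 1_U)$. By \eqref{shift} and \eqref{lead} the leading term comes from $T=U$, and its coefficient is $w^{\Sigma^+_\theta\setminus Z}\sum_{j\in U}g(w_j)$. Extending the sum over $U\cup Z$ does not change it. Expanding the product over $Z$, we find that in $S_u$
$$\sum_{Y\subset Z}(-1)^{|Y|}\,w^{\Sigma^+_\theta\setminus(Z\setminus Y)}F^+_{\theta,a-|Y|}=0.$$
The terms with $Y\ne\emptyset$ vanish by induction on $|Z|$, and (2) follows.

For (3), use $y$ in place of $x$ in \eqref{subsum}. Take $U=\{j:u_j<\theta-1\}\setminus Z$ and $A=U\cup\{j:u_j>\theta\}$, multiply by $r(u+\mathbf 1_U)$, and apply \eqref{lead} to $-u$.
\end{proof}

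For $a\ge1$ let $\fj_a\subset S_u$ be the ideal generated by all $F^\pm_{\theta,b}$ with $\alpha<\theta<\beta$ and $b\ge a$. It lies in degrees at least $a$, so
\begin{equation}\label{layers}
\dim S_u=\dim S_u/\fj_1+\sum_{q\ge2}\dim\fj_{q-1}/\fj_q .
\end{equation}

\subsection{}\label{xi}
Take $d=0$ and $m=n$. Given a set of indices $A$, an integer $p\ge1$, and $g\in tS[t]$ with $g(w_k)=0$ for all $k\notin A$, define
$$\xi(A,p,g)=\sum_{T\subset A,\,|T|=p}x^Ty^{A\setminus T}\sum_{j\in T}g(w_j).$$
Let $\cJ\subset P_n$ be the ideal generated by $\cI_n$ and all of these polynomials.

\begin{lem}
The ring $S/\ini_u\cJ$ is a quotient of $S_u/\fj_1$.
\end{lem}
\begin{proof}
Let $0<\theta<\frac12$ and $a\ge1$. Put $U=\{j:u_j>\theta\}$, which we may suppose non--empty, and $A=U\cup\{j:u_j<\theta-1\}$. The monomial $r(u)$ is divisible by $x^Uy^{A\setminus U}$. Multiply $\xi(A,|U|,t^aG_\theta)$ by the quotient. The term indexed by $T$ becomes an $S$--multiple of $r(u-\mathbf 1_U+\mathbf 1_T)$. By \eqref{lead}, the leading coefficient is $F^+_{\theta,a}$.
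\end{proof}

\section{Complete intersections}
\subsection{}\label{ci}
A \emph{profile} consists of a real number $\theta_0$ and a function $\nu:\R\setminus[\theta_0-1,\theta_0]\to\mathbb Z_{\ge0}$ of bounded support, which weakly decreases as one moves away from this interval on either side. Put $|\nu|=\int\nu$.

Let $u\in\R^m$ be generic, with no coordinate equal to $\theta_0$ or $\theta_0-1$. Call an index $i$ \emph{upper} if $u_i>\theta_0$, \emph{lower} if $u_i<\theta_0-1$, and \emph{central} otherwise. For upper $i$ set
$$N(i)=\{k:u_i-1<u_k<u_i\},\qquad g_i(t)=t^{\nu(u_i)}\prod_{k\in N(i)}(t-w_k),\qquad f_i=\sum_{u_j\ge u_i}g_i(w_j).$$
For lower $i$ make the same definitions with $N(i)=\{k:u_i<u_k<u_i+1\}$, summing over $u_j\le u_i$. If $c$ is the number of central indices, put
$$\Pi_\nu(u)=c!\prod_{i\text{ not central}}\bigl(|N(i)|+\nu(u_i)\bigr).$$

\begin{lem}
The quotient of $S$ by the $f_i$ and the power sums $\sum_jw_j^a$, $1\le a\le c$, has dimension $\Pi_\nu(u)$.
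\end{lem}
\begin{proof}
If some $g_i$ has degree zero then $f_i$ is a positive integer, and both sides vanish. Otherwise we have $m$ homogeneous polynomials of positive degree, and the product of their degrees is $\Pi_\nu(u)$. It suffices to show that any common zero $(w_1,\dots,w_m)\in\C^m$ is the origin.

We claim that if $i$ is upper, then every $w_j$ with $u_j\ge u_i$ is a root of $g_i$. We argue downwards from the largest $u_i$. If $i'$ is the next index above $i$, then $N(i')\subset N(i)\cup\{i\}$ and $\nu(u_{i'})\le\nu(u_i)$. By induction, each $w_j$ with $u_j\ge u_i$ is therefore either a root of $g_i$ or equal to $w_i$. Hence $f_i$ is a positive integer multiple of $g_i(w_i)$, and the claim follows. The same reasoning applies to lower indices.

It follows that every non--zero $w_j$ equals a central coordinate. So the $w_j$ take at most $c$ distinct non--zero values. Since their first $c$ power sums vanish, the Vandermonde determinant shows that they are all zero.
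\end{proof}

\subsection{}\label{forest}
The integral of $\Pi_\nu$ depends only on $|\nu|$.
\begin{lem}
We have $\int_{\R^m}\Pi_\nu(u)\,du=(m+|\nu|)^m$.
\end{lem}
\begin{proof}
Expand the product by letting each non--central $i$ either choose a parent in $N(i)$ or become a root of weight $\nu(u_i)$. The central indices are also roots. This expresses $\Pi_\nu$ as a sum over labelled rooted forests.

Whatever the position of a vertex, the possible positions of a child form a set of measure one. For a central vertex at $s$ this set is $(s-1,\theta_0-1)\cup(\theta_0,s+1)$. So, after integration, the trees with a root at a given position have exponential generating function $\tau(z)$, where $\tau=z\exp\tau$. The non--central roots contribute $\exp(|\nu|\tau)$, and the central roots contribute $\sum_c c!\,\tau^c/c!$. Thus
$$\sum_{m\ge0}\frac{z^m}{m!}\int_{\R^m}\Pi_\nu=\frac{\exp(|\nu|\tau)}{1-\tau}.$$
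By Lagrange inversion, the coefficient of $z^m$ on the right equals that of $s^m$ in $\exp((m+|\nu|)s)$.
\end{proof}

\subsection{}\label{tame}
Let $\nu_1$ be the profile with $\theta_0=\alpha$ which equals $1$ on $(\alpha,\beta)$ and $0$ elsewhere. Each of its polynomials $f_i$ is of one of three kinds: $F^-_{\theta,0}$ with $\theta<\alpha$, $F^+_{\theta,1}$ with $\alpha<\theta<\beta$, or $F^+_{\theta,0}$ with $\theta>\beta$. All of them vanish in $S_u/\fj_1$, by Lemma \ref{relations} and the definition of $\fj_1$. Lemma \ref{ci} gives
\begin{equation}\label{top}
\dim S_u/\fj_1\le\Pi_{\nu_1}(u),\qquad |\nu_1|=d+\tfrac12 .
\end{equation}

\begin{prop}
We have $\dim P_n/\cJ\le(2n+1)^n$.
\end{prop}
\begin{proof}
By Lemma \ref{xi}, \eqref{top}, \eqref{average} and Lemma \ref{forest}, the dimension is at most $2^n(n+\frac12)^n$.
\end{proof}

\subsection{}\label{deep}
We turn to the other terms in \eqref{layers}. Let $q\ge2$. Given a sequence $B=(b_1,\dots,b_{2q})$ of distinct indices, put $t_j=u_{b_j}+1$ for $j\le q$ and $t_j=u_{b_j}$ for $j>q$. Call $B$ \emph{admissible} if $\alpha<t_1<\dots<t_{2q}<\beta$. In that case define a profile $\nu_B$, with $\theta_0=t_q$, by
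$$\nu_B(s)=\begin{cases}\#\{b\in B:u_b>s-1\}&\text{if } s>\theta_0,\\ \#\{b\in B:u_b<s+1\}&\text{if } s<\theta_0-1.\end{cases}$$
The index $b_j$ contributes $1+|t_j-t_q|$ to $|\nu_B|$. Hence
\begin{equation}\label{mass}
|\nu_B|=2q+\sigma(t),\qquad\text{where}\quad \sigma(t)=\sum_{j>q}t_j-\sum_{j\le q}t_j .
\end{equation}
Write $u^B\in\R^{m-2q}$ for the vector obtained from $u$ by deleting the coordinates in $B$.

\begin{lem}
We have $\dim\fj_{q-1}/\fj_q\le\sum_B\Pi_{\nu_B}(u^B)$, where $B$ runs over the admissible sequences of length $2q$.
\end{lem}
\begin{proof}
Let the cut $\theta$ increase from $\alpha$ to $\beta$, and adjoin the elements $F^-_{\theta,q-1}$ to $\fj_q$ one after another. We finish with $\fj_{q-1}$. For $\theta$ close to $\alpha$ these elements are zero, by Lemma \ref{relations}(3). They change only when $\theta$ passes some $u_k$ or $u_k+1$. If $\theta'$ and $\theta$ are cuts just below and just above such a point, then
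\begin{align*}
F^-_{\theta,q-1}&=F^-_{\theta',q}-w_kF^-_{\theta',q-1}&&\text{at }u_k,\\
F^-_{\theta',q-1}&=F^-_{\theta,q}-w_kF^-_{\theta,q-1}&&\text{at }u_k+1.
\end{align*}
So the ideal does not grow at $u_k$. At $u_k+1$ it grows by a cyclic subquotient $L_k$, generated by $F^-_{\theta,q-1}$. This module is annihilated by
\begin{enumerate}
\item[(a)] $w_k$;
\item[(b)] $\fj_q$, and all $F^-_{\eta,q-1}$ with $\alpha<\eta<u_k+1$;
\item[(c)] $w^{\Sigma^\pm_\theta\setminus Z}$ for all $Z\subset\Sigma^\pm_\theta$ with $|Z|<q$.
\end{enumerate}
Here (a) follows from the second identity, (b) holds by construction, and (c) follows from Lemma \ref{relations}.

We cut $L_k$ into smaller cyclic modules. Go through the indices $j\in\Sigma^-_\theta\setminus\{k\}$ in increasing order of $u_j$. At each step replace the current module $L$ by the two modules $w_jL$ and $L/w_jL$, and in the second case \emph{mark} $j$. Stop when $q-1$ indices are marked. A branch which exhausts the list with fewer marks gives the zero module, by (c) with $Z$ consisting of $k$ and the marked indices. Next go through $\Sigma^+_\theta$ in decreasing order in the same way, stopping when $q$ of its members are marked. Again the unfinished branches are zero. Finally mark $k$.

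The marked indices form an admissible sequence $B$ with $b_q=k$, and each $B$ arises from at most one branch. The resulting cyclic module $L_B$ is annihilated by $w_b$ for all $b\in B$. Its generator is that of $L_k$ multiplied by all the unmarked $w_j$ which were visited. We claim that $L_B$ is annihilated by the polynomials $f_i$ attached to $\nu_B$ and $u^B$. Given this, Lemma \ref{ci} and Lemma \ref{relations}(1) show that $\dim L_B\le\Pi_{\nu_B}(u^B)$, as required.

Let $i\notin B$ be upper. Take a cut $\eta$ just below $u_i$, and put $Z=\{b\in B:u_b>u_i\}$. Setting $w_b=0$ for $b\in B$ turns $F^+_{\eta,|Z|}$ into $f_i$. If $|Z|<q$, then all of $\Sigma^+_\eta$ was visited. The generator of $L_B$ is then divisible by $w^{\Sigma^+_\eta\setminus Z}$, and Lemma \ref{relations}(2) applies. If $|Z|=q$, then $\alpha<\eta<\beta$ and $F^+_{\eta,q}\in\fj_q$, so (b) applies.

Let $i\notin B$ be lower. Take a cut $\eta$ just above $u_i+1$, and put $Z=\{b\in B:u_b<u_i\}$. Now $F^-_{\eta,|Z|}$ specialises to $f_i$, and $|Z|\le q-1$ because $u_i<u_k$. If $|Z|<q-1$, then all of $\Sigma^-_\eta$ was visited, and Lemma \ref{relations}(3) applies. If $|Z|=q-1$, then $\alpha<\eta<u_k+1$, and (b) applies.
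\end{proof}

\subsection{}\label{bessel}
We can now estimate $E_m$.
\begin{prop}
For $m\ge1$ we have $\dim E_m\le 50\,(2m)^m(1+4/m)^{-1/2}$.
\end{prop}
\begin{proof}
Take $d=2$, so that $\beta-\alpha=\frac52$. Let $\Delta_q(\ell)$ be the simplex $0<t_1<\dots<t_{2q}<\ell$, and note that $\sigma$ is invariant under translation. Insert \eqref{top} and Lemma \ref{deep} into \eqref{layers}, and apply \eqref{average}. For each $B$ integrate first over $u^B$, using Lemma \ref{forest} and \eqref{mass}. This yields
$$2^{-m}\dim E_m\le(m+\tfrac52)^m+\sum_{2\le q\le m/2}\frac{m!}{(m-2q)!}\int_{\Delta_q(5/2)}(m+\sigma(t))^{m-2q}\,dt .$$
Set $z_q(\ell)=\int_{\Delta_q(\ell)}e^{\sigma(t)}dt$ and $\kappa=(1+6/m)^{-1}$. For $q\ge2$ we have
$$\frac{m!}{(m-2q)!}\le e^{-6/m}m^{2q}\le\kappa m^{2q},\qquad (m+\sigma)^{m-2q}\le m^{m-2q}e^\sigma.$$
Therefore
\begin{equation}\label{Em}
\dim E_m\le(2m)^m\Bigl(e^{5/2}+\kappa\sum_{q\ge2}z_q(\tfrac52)\Bigr).
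\end{equation}

Put $z_0=1$. Integrating over the two outermost variables last gives
$$z_{q+1}(\ell)=\int_0^\ell(\ell-s)e^sz_q(s)\,ds .$$
In particular $z_0+z_1=e^\ell-\ell$. The series $\Phi=\sum_{q\ge0}z_q$ converges locally uniformly, since $z_q(\ell)\le \ell^{2q}e^{q\ell}/(2q)!$. It satisfies $\Phi''=e^\ell\Phi$, $\Phi(0)=1$ and $\Phi'(0)=0$. In terms of the modified Bessel functions, then,
$$\Phi(\ell)=2K_1(2)\,I_0(2e^{\ell/2})+2I_1(2)\,K_0(2e^{\ell/2}).$$
We have $6<2e^{5/4}<7$, and by \cite[Chapter 9]{AS}
$$K_1(2)<0.14,\qquad I_0(7)<169,\qquad I_1(2)<1.6,\qquad K_0(6)<0.002.$$
Hence $\Phi(\frac52)<47.4$, and so $e^{5/2}+\sum_{q\ge2}z_q(\frac52)=\Phi(\frac52)+\frac52<50$.

Since $e^{5/2}<13$, the bracket in \eqref{Em} is at most $13(1-\kappa)+50\kappa$. With $s=1/m$ this equals $(50+78s)/(1+6s)$. It remains to observe that for $0\le s\le 1$
$$2500(1+6s)^2-(50+78s)^2(1+4s)=12200s+52716s^2-24336s^3\ge0.\qedhere$$
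\end{proof}

\section{A cohomology group on $T^*\PP^1$}
\subsection{}
The surface $X$ is covered by the two charts
$$X_1=\operatorname{Spec}\C[x^2,y/x],\qquad X_2=\operatorname{Spec}\C[y^2,x/y].$$
We compute cohomology with this cover, so that $H^1$ is right exact. The ideal sheaf of the exceptional curve $\PP^1$ is $\cL=\cO(2)$, generated by $x^2$ on $X_1$ and by $y^2$ on $X_2$. We have
\begin{equation}\label{split}
\cL(X_1)+\cL(X_2)=\cL(X_1\cap X_2),\qquad \cL(X_1)\cap\cL(X_2)=\fa .
\end{equation}

The rings $\C[x,y/x]$ and $\C[y,x/y]$ glue to a sheaf of algebras on $X$ with local bases $1,x$ and $1,y$. This is the bundle $\cO\oplus\cO(1)$, and $\cN$ is the kernel of the multiplication map from $P\otimes\cO$ onto it. Thus $\cN$ is a sheaf of ideals, and is a direct summand of the $\cO$--module $P\otimes\cO$ on each chart.

A local section of $\cL\otimes P_n$ is a function $\phi(v)=\phi(v;v_1,\dots,v_n)$ of an additional point $v=(x,y)$. By the local splitting, it belongs to $\cL\otimes\cN^{\otimes n}$ precisely when $\phi(v_i)=0$ for $i=1,\dots,n$.

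\subsection{}\label{trace}
The next result relates $C_n$ to the ideal $\cJ$.
\begin{prop}
There is a $P_n$--linear map $\Psi:C_n\to D_W$ whose image contains $\cJ/\cI_n$.
\end{prop}
\begin{proof}
Let $\phi$ be a section of $\cL\otimes\cN^{\otimes n}$ over $X_1\cap X_2$. By \eqref{split} we may write $\phi=\phi_1-\phi_2$, with $\phi_1\in\cL(X_1)\otimes P_n$ and $\phi_2\in\cL(X_2)\otimes P_n$. For each $i$,
$$\phi_1(v_i)=\phi_2(v_i)\in P_n[x_i^{-1}]\cap P_n[y_i^{-1}]=P_n .$$
Let $\Psi(\phi)$ be the class of $\sum_i\phi_1(v_i)$. A different decomposition changes $\phi_1$ by an element of $\fa\otimes P_n$, and so changes the sum by an element of $\cI_n$. If $\phi$ is a coboundary, we can arrange that every $\phi_1(v_i)$ is zero. Hence $\Psi$ is well defined on $C_n$, and it is $P_n$--linear.

Given $A$, $p$ and $g$ as in \ref{xi}, consider the rational function of $s$
$$\frac{g(w)\,x}{y+sx}\prod_{k\in A}(y_k+sx_k).$$
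Let $\phi_1$ and $\phi_2$ be the coefficients of $s^{p-1}$ in its expansions at $s=\infty$ and $s=0$ respectively. Since $w$ divides $g(w)$, they are sections of $\cL\otimes P_n$ over $X_1$ and $X_2$. Under the substitution $v=v_i$, both expansions become zero if $i\notin A$. If $i\in A$, both become the polynomial $g(w_i)x_i\prod_{k\in A\setminus\{i\}}(y_k+sx_k)$. So $\phi_1-\phi_2$ defines a class in $C_n$, and $\Psi$ sends it to $\xi(A,p,g)$.
\end{proof}

\subsection{}\label{factors}
For $k\ge4$ put
$$\gamma_k=\sum_{j\ge1}\max(k-2j-1,0)=\lfloor(k-2)^2/4\rfloor,$$
so that $\gamma_4,\gamma_5,\dots$ are $1,2,4,6,9,\dots$.
\begin{prop}
We have $\dim\overline C_n\le\sum_{k=4}^n\gamma_k\binom nk\dim E_{n-k}$.
\end{prop}
\begin{proof}
For $j\ge1$ let $C^j$ be the image of $H^1(X,\cL^j\otimes\cN^{\otimes n})$ in $C_n=C^1$. These are $P_n$--submodules. For the grading by total degree in $v,v_1,\dots,v_n$, the module $C^j$ lies in degrees at least $2j$, so the filtration is finite in each degree. Writing $\cN_0$ for the restriction of $\cN$ to $\PP^1$, the factor $C^j/C^{j+1}$ is a quotient of
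$$H^1(\PP^1,\cO(2j)\otimes\cN_0^{\otimes n}).$$

On $\PP^1$ the evaluation map kills $\m^2$. It sends the constants isomorphically to $\cO$, and sends the linear forms onto $\cO(1)$ with kernel $\cO(-1)$. We obtain an exact sequence of sheaves of $P$--modules
$$0\longrightarrow\m^2\otimes\cO\longrightarrow\cN_0\longrightarrow\cO(-1)\longrightarrow0 .$$
It splits over $\cO$, and $\m$ acts by zero on $\cO(-1)$. So the cohomology group above has a filtration by $P_n$--submodules, with one factor
$$H^1(\PP^1,\cO(2j-k))\otimes(\m^2)^{\otimes(n-k)}$$
for each set of $k$ indices, $0\le k\le n$. The variables with those $k$ indices act on this factor by zero. Its quotient by $\cI_n$ therefore has dimension $\max(k-2j-1,0)\dim E_{n-k}$. Since taking the quotient by $\cI_n$ is right exact, the result follows by summation.
\end{proof}

\subsection{}\label{small}
Proposition \ref{factors} shows that $\overline C_n=0$ for $n\le3$ and that $\dim\overline C_4\le1$. For $n=5$ it gives the bound $37$, which can be improved.
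\begin{lem}
We have $\dim\overline C_5\le33$.
\end{lem}
\begin{proof}
Only $j=1$ contributes in the preceding proof, so $C_5$ is a quotient of
$$H^1(\PP^1,\cO(2)\otimes\cN_0^{\otimes5})=H^1(\cO(-3))\oplus\bigoplus_{i=1}^5H^1(\cO(-2))\otimes\m^2 .$$
The last five summands form a submodule. Dividing by $\cI_5$ times this submodule replaces each $\m^2$ by $\m^2/\m^4$, and leaves a space of dimension $2+5\cdot7=37$.

Let $P_{(a)}$ denote the forms of degree $a$ in $P$. Multiplication by the quadratic power sums maps $H^1(\cO(-3))\otimes P_{(2)}$ to the five copies of $H^1(\cO(-2))\otimes P_{(3)}$. Each component of this map is induced by the first arrow of the exact sequence
$$0\longrightarrow\cO(-3)\otimes P_{(2)}\longrightarrow\cO(-2)\otimes P_{(3)}\longrightarrow\cO(1)\longrightarrow0 .$$
As $H^1(\cO(1))=0$, each component is surjective. So at least four further dimensions are killed in $\overline C_5$.
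\end{proof}

\section{Diagonal coinvariants}
We now assemble the estimates. Recall that $R_W$ is Gordon's quotient of $D_W$, of dimension $(2n+1)^n$ in type $B_n$.

\begin{thm}
Let $W$ be the Weyl group of type $B_n$.
\begin{enumerate}
\item $(2n+1)^n\le \dim D_W\le (2n+1)^n+\dim\overline C_n$.
\item For $n=1,\dots,5$ the dimension of $\overline C_n$ is $0,0,0,1,33$, and the upper bound in (1) is attained.
\item For all $n$ we have $\dim \overline C_n<0.0017\,(2n+1)^n$. Consequently
$$1\le \frac{\dim D_W}{\dim R_W}<1.0017.$$
\end{enumerate}
\end{thm}
\begin{proof}
The first inequality in (1) is the main theorem of \cite{gordon}. The map $\Psi$ of Proposition \ref{trace} factors through $\overline C_n$, so $\dim\cJ/\cI_n\le\dim\overline C_n$. Together with Proposition \ref{tame}, this gives the second inequality.

By \ref{small}, the numbers in (2) are upper bounds for $\dim\overline C_n$. For $n\le3$ there is nothing more to prove. For $n=4$ and $5$, equality follows from (1) and Haiman's values $9^4+1$ and $11^5+33$, \cite[Section 7]{haiman}.

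The same upper bounds give (3) for $n\le5$, so let $n\ge6$. We claim that for $4\le k\le n$
\begin{equation}\label{term}
\binom nk\dim E_{n-k}\le 25\,\frac{\sqrt k}{(2e)^k\,k!}\,(2n)^n .
\end{equation}
We use the fact, familiar from the proof of Stirling's formula, that $r!\,e^r/r^{r+1/2}$ decreases for $r\ge1$. If $k=n$, it shows that the right side of \eqref{term} is at least $25/e$, while the left side is $1$. If $m=n-k\ge1$, it shows that
$$\binom nk(2m)^m\le\frac{(2n)^n}{(2e)^k\,k!}\sqrt{\frac nm}.$$
Since $n/m=1+k/m\le\frac k4(1+4/m)$, the claim follows from Proposition \ref{bessel}.

Proposition \ref{factors} and \eqref{term} now give
$$\frac{\dim\overline C_n}{(2n+1)^n}\le25\Bigl(\frac{2n}{2n+1}\Bigr)^n\sum_{k\ge4}\frac{\gamma_k\sqrt k}{(2e)^k\,k!}.$$
The first term of the series is $1/(192e^4)<9.54\cdot10^{-5}$. As $\gamma_{k+1}\le2\gamma_k$, the ratio of consecutive terms is at most $\sqrt5/(10e)<1/12$. Moreover $(2n/(2n+1))^n<(10/11)^5<0.621$. We conclude that
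$$\frac{\dim\overline C_n}{(2n+1)^n}<25\cdot0.621\cdot\frac{12}{11}\cdot9.54\cdot10^{-5}<0.0017.\qedhere$$
\end{proof}

\end{document}
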